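\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Sine}{\mathrm{Sine}_1}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Random matrix statistics for the Robin problem on rectangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Robin spectrum of a rectangle when the Robin coefficient varies along the boundary. For a random coefficient slightly rougher than white noise, and almost every aspect ratio, we show that the eigenvalues almost surely have the local statistics of the Gaussian Orthogonal Ensemble. In particular, the nearest-neighbour gaps, normalized by Weyl's law, follow the Gaudin--Mehta distribution. A bounded coefficient, in contrast, leaves the Neumann statistics unchanged: almost all Robin--Neumann gaps are close to their mean, and on a Diophantine rectangle the pair correlation is Poissonian.
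\end{abstract}

\maketitle

\section{Statement of main results}

Let $\Rc_L=[0,1]\times[0,L]$, and let $\sigma$ be a real function on its boundary. The Robin problem asks for the solutions of $-\Delta u=\lambda u$ satisfying
\[
\frac{\partial u}{\partial n}(x)+\sigma(x)u(x)=0,\qquad x\in\partial\Rc_L,
\]
where $n$ is the outward normal. We list the eigenvalues as $\lambda_1(\sigma)\le\lambda_2(\sigma)\le\cdots$, so that $\lambda_j(0)$ is the Neumann spectrum. By Weyl's law they have density $\rho=L/4\pi$. Our aim is to find out how far the boundary condition can change their statistics on the scale of the mean spacing $1/\rho$.

Rudnick and Wigman \cite{RW} treated constant $\sigma>0$, where the variables separate. They showed that on a Diophantine rectangle the pair correlation is Poissonian, as the Berry--Tabor conjecture \cite{BT} predicts, and they asked what happens for variable $\sigma$. We shall see that the Neumann statistics persist for every bounded $\sigma\ge0$, while a sufficiently rough $\sigma$ produces the statistics that Bohigas, Giannoni and Schmit \cite{BGS} conjectured for chaotic billiards.

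\subsection{Random matrix statistics}

Let $\Gamma=[0,1]\times\{0\}$ be the bottom side, and let $e_0=1$, $e_q(x)=\sqrt2\cos(\pi qx)$. Fix $B>0$, put $w_q=(\log(q+1))^{B/2}$, and let $g_q$ be independent standard Gaussians. We define
\[
\sigma_N=\xi_N+C_N,\qquad \xi_N=\sum_{1\le q<N}w_qg_qe_q,\qquad C_N=\sum_{1\le q<N}\frac{w_q^2}{\pi q}.
\]
Let $H_N$ be the Laplacian on $\Rc_L$ with Robin function $\sigma_N$ on $\Gamma$ and the Neumann condition on the other sides. The series $\xi_N$ is white noise with a logarithmic enhancement. As for the Anderson Hamiltonian \cite{AC}, the constant $C_N$ is what makes the limit $N\to\infty$ exist.

\begin{proposition}\label{prop:H}
Fix $L$. Almost surely, as $N\to\infty$ through powers of $2$, the operators $H_N$ converge in the norm resolvent sense to a self-adjoint operator $H$. It extends the Laplacian on smooth functions that vanish near $\Gamma$ and satisfy the Neumann condition elsewhere. Its spectrum $\lambda_1\le\lambda_2\le\cdots$ is discrete, $\lambda_j\sim j/\rho$, and uniformly in $j$,
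\begin{equation}\label{eq:rate}
|\lambda_j-\lambda_j(H_N)|\ll N^{-1/5}(1+|\lambda_j|).
\end{equation}
\end{proposition}

Let $\Sine$ be the point process of intensity one that describes the bulk eigenvalues of the Gaussian Orthogonal Ensemble (GOE). If $E_1(s)$ is the probability that it has no point in $(0,s]$, then $p_{\rm GOE}=E_1''$ is the Gaudin--Mehta spacing density \cite{Mehta}.

\begin{theorem}\label{thm:GOE}
There is an absolute constant $B_0$ so that for $B\ge B_0$ and almost every $L>0$, the following holds almost surely. If $E$ is uniformly distributed in $[0,T]$, then the point process $\{\rho(\lambda_j-E)\}_{j\ge1}$ converges in distribution to $\Sine$ as $T\to\infty$. Moreover, for every $s\ge0$,
\[
\lim_{J\to\infty}\frac1J\#\{j\le J:\ \rho(\lambda_{j+1}-\lambda_j)\le s\}=\int_0^sp_{\rm GOE}(t)\,dt .
\]
\end{theorem}

The randomness is used only to select the boundary condition. The conclusion concerns the whole spectrum of one operator, whose eigenfunctions solve the Helmholtz equation in a Euclidean rectangle. Its levels repel linearly, and it has arbitrarily large gaps. By \eqref{eq:rate}, the first $N^{1/6}$ eigenvalues of the smooth problem $H_N$ have the same limiting gap distribution.

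Random matrix statistics for billiards with rough or diffusely reflecting walls have long been predicted in physics, see Frahm and Shepelyansky \cite{FS} and Blanter, Mirlin and Muzykantskii \cite{BMM}. The rigorous results on Laplacians known to us from the literature are of a different kind. Valk\'o and Vir\'ag \cite{VV} obtained $\Sine$ for a sequence of discrete Schr\"odinger operators on growing boxes. The GOE fluctuations found for random hyperbolic surfaces \cite{Rudnick,RW2} and for random perturbations of Anosov systems \cite{Moy} concern windows containing many eigenvalues. For flat tori and boxes the known results concern pair and triple correlations \cite{EMM,ABR,KMW}, and the spacing distribution of a generic rectangle is still open. We stress that Theorem~\ref{thm:GOE} does not prove the conjecture of \cite{BGS} for any chaotic billiard, and that its Robin coefficient is a distribution rather than a function.

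In the proof we show that near a typical energy, $H$ is described by a diagonal matrix plus a Gaussian one, as in the model of Rosenzweig and Porter \cite{RP}. We then appeal to a universality theorem of Landon, Sosoe and Yau \cite{LSY}. The difficulty is that the boundary supplies only a one-dimensional family of random variables. The Gaussian entries are independent only if the lattice points in a thin elliptic annulus have first coordinates with distinct sums and differences. We prove that this is typically so in Proposition~\ref{prop:sidon}, although no asymptotics are known for the relevant four-level correlation.

\subsection{Robin--Neumann gaps and pair correlation}

We next turn to bounded $\sigma$, on all four sides. Following \cite{RWY}, put
\[
d_j(\sigma)=\lambda_j(\sigma)-\lambda_j(0),\qquad \bar d=\frac2L\int_{\partial\Rc_L}\sigma .
\]

\begin{theorem}\label{thm:gaps}
For every rectangle, every bounded measurable $\sigma\ge0$ and all $\delta,\epsilon>0$,
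\[
\#\{j\le J:\ |d_j(\sigma)-\bar d|>\delta\}\ll_{L,\sigma,\delta,\epsilon}J^{1/2+\epsilon}.
\]
\end{theorem}

Thus if one of the Robin and Neumann spectra has a limiting spacing distribution, then the other has the same one. Recall that $L^2$ is Diophantine if for some $\kappa$ we have $|L^2-p/q|>q^{-\kappa}$ for all integers $p$ and $q>1$.

\begin{theorem}\label{thm:PC}
If $L^2$ is Diophantine and $\sigma\ge0$ is bounded and measurable, then for all $f\in C_c^\infty(\R)$,
\[
\lim_{J\to\infty}\frac1J\sum_{j\ne j'\le J}f\big(\rho(\lambda_j(\sigma)-\lambda_{j'}(\sigma))\big)=\int_\R f .
\]
\end{theorem}

These two theorems answer the question of \cite{RW} for the gaps and the pair correlation. We do not consider multiplicities. It would be interesting to understand white noise itself, $B=0$, where we expect statistics that are neither Poisson nor GOE.

\section{The Neumann basis}

\subsection{Matrix elements}

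Put $\alpha=L^{-2}$. The Neumann Laplacian $H_0$ has orthonormal eigenfunctions $L^{-1/2}e_n(x)e_m(y/L)$, indexed by the \emph{modes} $k=(n,m)=(n_k,m_k)\in\Z_{\ge0}^2$, with eigenvalues
\[
\Lambda_k=\pi^2(n^2+\alpha m^2),\qquad \#\{k:\Lambda_k\le t\}=\rho t+O(\sqrt t).
\]
The restriction to $\Gamma$ is $c_me_n$, where $c_0^2=1/L$ and $c_m^2=2/L$ for $m\ge1$. For a bounded function $\varphi$ on $\Gamma$, let $V(\varphi)$ be the form $u\mapsto\int_\Gamma\varphi u^2$. Its matrix elements are $c_mc_{m'}\int\varphi e_ne_{n'}$. With $\varphi_q=\int\varphi e_q$ and $n\ge1$,
\begin{equation}\label{eq:entries}
\int\varphi e_ne_{n'}=\begin{cases}2^{-1/2}(\varphi_{n+n'}+\varphi_{|n-n'|}),& n'\ne0,n,\\ \varphi_0+2^{-1/2}\varphi_{2n},&n'=n,\\ \varphi_n,&n'=0.\end{cases}
\end{equation}
Accordingly, the \emph{frequencies} of an unordered pair of modes $k,l$ are $n_k+n_l$ and, if $k\ne l$, also $|n_k-n_l|$.

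\begin{lemma}\label{lem:pairs}
Let $q\ge0$ and $1\le Z\le X$. The number of pairs with frequency $q$, with $\Lambda_k,\Lambda_l\le5X^2$ and with $|\Lambda_k-\Lambda_l|\le Z$ is $\ll ZX^{1+\epsilon}$.
\end{lemma}

\begin{proof}
There are $O(X)$ choices of $(n_k,n_l)$, and then $O(Z)$ choices of $m_k^2-m_l^2$. A nonzero value has $O(X^\epsilon)$ representations. If $m_k=m_l$, then either $k=l$ and $2n_k=q$, or $n_k\le Z$. This leaves $O(ZX)$ pairs.
\end{proof}

\subsection{Eliminating distant modes}

Given $E\in\R$ and $M\ge1$, let $P$ be the projection onto the modes with $|\Lambda_k-E|\le M$, and let $Q=1-P$. Let $d$ be the diagonal operator with entries $d_k=\max(|\Lambda_k-E|,M)$, and put
\[
T(\varphi)=d^{-1/2}V(\varphi)d^{-1/2},\qquad r_n=\sum_m\frac{c_m^2}{d_{(n,m)}} .
\]
The map $u\mapsto(d^{-1/2}u)|_\Gamma$ is a co-isometry followed by the operator $r^{1/2}:e_n\mapsto r_n^{1/2}e_n$. Hence
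\begin{equation}\label{eq:Tnorm}
\|T(\varphi)\|=\|r^{1/2}\varphi\,r^{1/2}\|_{L^2(\Gamma)\to L^2(\Gamma)} .
\end{equation}
For fixed $n$ and $D\ge1$, there are $O(\sqrt D)$ values of $m$ with $|\Lambda_{(n,m)}-E|\le D$. So $r_n\ll M^{-1/2}$, and the modes with $|\Lambda_k-E|>D$ contribute $O(D^{-1/2})$ to $r_n$. If $Q_D$ is the projection onto these modes, then
\begin{equation}\label{eq:Tfar}
\|T(\varphi)\|\ll\|\varphi\|_\infty M^{-1/2},\qquad \|T(\varphi)Q_D\|\ll\|\varphi\|_\infty(MD)^{-1/4}.
\end{equation}

\begin{lemma}\label{lem:schur}
Let $V$ be a symmetric form for which $T=d^{-1/2}Vd^{-1/2}$ is compact and $\|QTQ\|\le1/4$. For $|\lambda-E|\le M/4$ put $\Jc_\lambda=Q(H_0-\lambda)d^{-1}$. Then $\Jc_\lambda+QTQ$ has an inverse of norm at most $2$ on the range of $Q$. The number of eigenvalues of $H_0+V$ below $\lambda$ is $\#\{k:\Lambda_k<E-M\}$ plus the number of eigenvalues below $\lambda$ of the finite matrix
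\[
P(H_0+V)P-\Sigma(\lambda),\qquad \Sigma(\lambda)=M\cdot PTQ(\Jc_\lambda+QTQ)^{-1}QTP .
\]
\end{lemma}

\begin{proof}
We need the negative index of $(H_0-\lambda)d^{-1}+T$. The entries of $\Jc_\lambda$ have modulus at least $3/4$. Thus $\Jc_\lambda+tQTQ$ is invertible for $0\le t\le1$, and has the same negative index as $\Jc_\lambda$. Now take the Schur complement of this block, and use Sylvester's law of inertia.
\end{proof}

We shall also use the standard fact that a polynomial of degree at most $2$ in the $g_q$ differs from its mean by more than $t$ standard deviations with probability $O(e^{-ct})$, see \cite[Chapter 6]{Janson}.

\section{The limiting operator: proof of Proposition \ref{prop:H}}

In this section $A\prec A'$ means $A\ll(\log N)^{O_B(1)}A'$, and the implied constants may depend on $L$ and on the sample. The bounds on random quantities follow from the tail estimate just quoted and the Borel--Cantelli lemma, using a net of points for sup norms.

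For a cosine polynomial $\varphi$, let $\varphi^{(i)}$ be its part with $2^i\le q<2^{i+1}$, and put $\|\varphi\|_*=|\varphi_0|+\sum_i2^{-i/2}\|\varphi^{(i)}\|_\infty$.

\begin{lemma}\label{lem:form}
We have $\big|\int_\Gamma\varphi v^2\big|\ll\|\varphi\|_*\|v\|_{L^2}^{1/2}\|v\|_{H^1}^{3/2}$.
\end{lemma}

\begin{proof}
Write $f=v|_\Gamma=f_1+f_2$, where $f_1$ consists of the terms $e_n$ with $n<2^{i-1}$. Then $\int\varphi^{(i)}f_1^2=0$, so
\[
\Big|\int\varphi^{(i)}f^2\Big|\le2\|\varphi^{(i)}\|_\infty\|f\|_2\|f_2\|_2\ll2^{-i/2}\|\varphi^{(i)}\|_\infty\|f\|_2\|f\|_{H^{1/2}} .
\]
Sum over $i$, and use the trace bounds $\|f\|_{H^{1/2}}\ll\|v\|_{H^1}$ and $\|f\|_2^2\ll\|v\|_{L^2}\|v\|_{H^1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
Let $a_N(v)=\int|\nabla v|^2+\int_\Gamma\sigma_Nv^2$ be the form of $H_N$. Since $\|\sigma_N\|_*\prec1$, for every $\epsilon>0$ we have
\begin{equation}\label{eq:coercive}
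\big|a_N(v)-\|\nabla v\|^2\big|\le\epsilon\|\nabla v\|^2+O_\epsilon\big((\log N)^{O_B(1)}\big)\|v\|^2 .
\end{equation}
To compare $a_{2N}$ with $a_N$ we use a substitution in the spirit of Hairer and Labb\'e \cite{HL}. Put $\xi^*=\xi_{2N}-\xi_N$, $C^*=C_{2N}-C_N$, and
\[
h=1+U,\qquad U=-\sum_{N\le q<2N}w_qg_qe_q(x)\frac{\cosh(\pi q(L-y))}{\pi q\sinh(\pi qL)} .
\]
Then $h$ is harmonic, its normal derivative is $-\xi^*$ on $\Gamma$ and zero elsewhere, and $\|U\|_\infty\prec N^{-1/2}$. Green's formula gives
\[
a_{2N}(hv)=\int h^2|\nabla v|^2+\int_\Gamma(\sigma_N+Z)v^2,
\]
where
\[
Z=2\sigma_NU+(C^*+\xi^*U)+\big[(\sigma_N+\xi^*)U^2+C^*(2U+U^2)\big].
\]
As $\|\sigma_N\|_\infty+\|\xi^*\|_\infty\prec N^{1/2}$, we have $\|Z\|_\infty\prec1$, and the square bracket is $\prec N^{-1/2}$. The Fourier coefficients of the first two terms have variance $\prec1/N$. Their means are $\prec1/N$, because $C^*$ cancels the constant term of $\E(\xi^*U)$ up to an exponentially small error. So all Fourier coefficients of $Z$ are $\prec N^{-1/2}$. It follows that $\|Z^{(i)}\|_\infty\prec\min(2^iN^{-1/2},1)$, and $\|Z\|_*\prec N^{-1/4}$. By Lemma~\ref{lem:form} and \eqref{eq:coercive},
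\begin{equation}\label{eq:step}
|a_{2N}(hv)-a_N(v)|\prec N^{-1/4}\big(|a_N(v)|+\|v\|^2\big).
\end{equation}

By the min-max principle, $|\lambda_j(H_{2N})-\lambda_j(H_N)|\ll N^{-1/5}(1+|\lambda_j(H_N)|)$. Hence each eigenvalue converges at the rate \eqref{eq:rate}, and $H_N+\kappa\ge1$ for some $\kappa$ independent of $N$. By \eqref{eq:step}, the forms of $h(H_{2N}+\kappa)h$ and $H_N+\kappa$ have ratio $1+O(N^{-1/5})$. So the resolvents $(H_N+\kappa)^{-1}$ converge in norm to a compact operator. The limit maps $(\kappa-\Delta)u$ to $u$ for every smooth $u$ as in the statement. It therefore has dense range, and is the resolvent of an operator $H$ as claimed. Finally, \eqref{eq:coercive} and \eqref{eq:rate} with $N\asymp j^{10}$ give $\lambda_j\sim\lambda_j(0)\sim j/\rho$.
\end{proof}

\section{Lattice points in thin annuli}

Fix a compact interval $\mathcal A\subset(0,\infty)$ of values of $\alpha$. In this section and the next two, $X$ is a large power of $2$, and
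\[
\ell=\log X,\qquad W=\ell^B,\qquad M=W^{5/2},\qquad M_2=W^{40},\qquad Y=W^{100}.
\]
The exponent $C$ in $\ell^C$ is always an absolute constant, independent of $B$. We take $B_0$ so large that every such power is at most $W^{1/100}$. Implied constants may depend on $B$ and $\mathcal A$, and $A\prec A'$ now means $A\ll\ell^{O_B(1)}A'$.

\subsection{Good energies}

For $E\in[X^2,4X^2]$ put
\[
\Sc(E)=\{k:|\Lambda_k-E|\le M\},\qquad \Sc_2(E)=\{k:|\Lambda_k-E|\le M_2\}.
\]
Let $\Dc(E)$ and $\Dc_2(E)$ be the sets of frequencies of pairs from $\Sc(E)$ and $\Sc_2(E)$ respectively. Split $[0,X)$ into $\lceil\ell^{12}\rceil$ equal intervals, called \emph{sectors}. For a union $I$ of consecutive sectors, let
\[
\Nc_I(t)=\#\{k:n_k\in I,\ \Lambda_k\le t\},\qquad \rho_I(t)=\frac{\Nc_I(t+X^{3/2})-\Nc_I(t)}{X^{3/2}} .
\]
The sum of $\rho_I(E)$ over all sectors is $\rho+O(X^{-1/2})$. We call $E$ \emph{good} (for $\alpha$) if the following hold.
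\begin{enumerate}
\item[(a)] For every such $I$ and all $|h|\le X$,
\[
|\Nc_I(E+h)-\Nc_I(E)-h\rho_I(E)|\le\ell^C\big((1+|h|)^{1/2}+|h|X^{-1/4}\big).
\]
\item[(b)] Every mode in $\Sc_2(E)$ has $n,m\ge X/Y$. Any two distinct ones satisfy $|n-n'|,|m-m'|\ge X/Y$ and $\gcd(n,n'),\gcd(m,m')\le Y$.
\item[(c)] The frequencies of the pairs from $\Sc_2(E)$ are all distinct.
\end{enumerate}
Probabilities in this section refer to the uniform choice of $(\alpha,E)\in\mathcal A\times[X^2,4X^2]$.

\begin{lemma}\label{lem:ab}
For a suitable $C$, conditions \textup{(a)} and \textup{(b)} hold with probability $1-O(\ell^{-10})$.
\end{lemma}

\begin{proof}
Let $\theta_I(s)=\sum_{n\in I}e^{i\pi^2n^2s}$, and let $\theta(s)$ be the same sum over $0\le n\le X(\min\mathcal A)^{-1/2}$. Since $\sum_{n\ne n'\ll X}|n^2-n'^2|^{-1}\ll\ell^2$, we have
\[
\int_{-S}^S|\theta_I(s)|^2ds\ll SX+\ell^2,\qquad \int_{\mathcal A}|\theta(\alpha s)|^2d\alpha\ll X+\frac{\ell^2}{|s|} .
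\]
For $1\le h\le X$, the Fourier transform of $1_{(0,h]}-hX^{-3/2}1_{(0,X^{3/2}]}$ is $\ll\min(h,|s|^{-1})\min(1,X^{3/2}|s|)$. Apply Plancherel's theorem and split into dyadic ranges of $s$. This gives
\[
\frac1{X^2}\int_{\mathcal A}\int_{X^2/2}^{9X^2/2}|\Nc_I(t+h)-\Nc_I(t)-h\rho_I(t)|^2\,dt\,d\alpha\ll\ell^4(h+h^2X^{-1/2}).
\]
For $|t-E|\le X$ we have $\rho_I(t)=\rho_I(E)+O(X^{-1/2})$. Let $D\le X$ be a power of $2$. Every interval from $E$ to $E+h$, with $h\in\Z$ and $|h|\le D$, is a union of $O(\ell)$ dyadic subintervals of $[E-D,E+D]$. By Cauchy--Schwarz, the maximum over these $h$ of the square of the left side of (a) has mean $\ll\ell^6(D+D^2X^{-1/2})$. Now (a) follows from Markov's inequality, a union bound over $I$ and $D$, and monotonicity in $h$.

There are $O(X^2/Y)$ relevant modes with a coordinate below $X/Y$, so $\Sc_2(E)$ contains one with probability $O(M_2/Y)$. Two distinct modes of $\Sc_2(E)$ with larger coordinates have $|n^2-n'^2|\asymp|m^2-m'^2|\ne0$. A given such pair lies in $\Sc_2(E)$ with probability
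\begin{equation}\label{eq:pairprob}
\ll\frac{M_2^2}{X^2|m^2-m'^2|}.
\end{equation}
Summing over $m\ne m'$ gives $O(M_2^2\ell^2X^{-2})$ for each $(n,n')$. Only $O(X^2/Y)$ pairs $(n,n')$ violate (b), and the same argument applies to $(m,m')$. So (b) fails with probability $O(M_2^2\ell^2/Y)$.
\end{proof}

\subsection{Distinct sums and differences}

\begin{proposition}\label{prop:sidon}
The probability that \textup{(b)} holds and \textup{(c)} fails is $\prec X^{-1/10}$.
\end{proposition}

\begin{proof}
If this happens, then there are modes $(n_i,m_i)\in\Sc_2(E)$, $1\le i\le4$, not necessarily distinct, with either
\[
n_1+n_2=n_3+n_4,\quad\{n_1,n_2\}\cap\{n_3,n_4\}=\emptyset,\qquad\text{or}\qquad n_1+n_2+n_3=n_4 .
\]
Write the relation as $\sum\varepsilon_in_i=0$ with $\varepsilon_i=\pm1$. In both cases
\begin{equation}\label{eq:nondeg}
\Big|\sum\varepsilon_i/n_i\Big|\succ1/X .
\end{equation}
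This is clear in the second case. In the first, the sum equals $(n_1+n_2)(n_1-n_3)(n_1-n_4)/n_1n_2n_3n_4$.

Call $(\mathbf n,\mathbf m)\in\Z^4\times\Z^4$ \emph{admissible} if it satisfies such a relation and the inequalities in (b), and if all four modes lie in $\Sc_2(E)$ for some $\alpha$ and $E$. Then
\begin{equation}\label{eq:adm}
n_i^2+\alpha m_i^2=t+O(M_2),\qquad t=E/\pi^2 .
\end{equation}
By \eqref{eq:pairprob}, each admissible tuple occurs with probability $\prec X^{-4}$. So it suffices to show that there are $\prec X^{4-\delta}$ of them, where $\delta=1/10$.

\smallskip
\emph{Step 1: each $\mathbf m$ belongs to $\prec1$ admissible tuples.} With $\tau=t/\alpha$, we have $\tau-m_i^2\succ X^2$ and $|n_i-\sqrt\alpha(\tau-m_i^2)^{1/2}|\prec1/X$. The function $\Phi(\tau)=\sum\varepsilon_i(\tau-m_i^2)^{1/2}$ thus satisfies $|\Phi(\tau)|\prec1/X$, and $|\Phi'(\tau)|\succ1/X$ by \eqref{eq:nondeg}. On the range in question $|\Phi''|\prec X^{-3}$. Cutting this range into $\prec1$ short pieces, we find that $\tau$ is confined to $\prec1$ intervals of length $\prec1$. On each of them, all ratios $n_i/n_j$ are determined to within $\prec X^{-2}$. Distinct fractions with denominators $O(X)$ are $\gg X^{-2}$ apart, and $\gcd(n_i,n_j)\le Y$ for distinct modes. The claim follows.

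In particular, only $\prec X^3$ admissible tuples have a repeated mode. From now on the four modes are distinct.

\smallskip
\emph{Step 2: crowded triples.} We use a duality argument of the kind introduced by Huxley \cite{Huxley}. Consider triples $m=(m_1,m_2,m_3)$ of size $O(X)$ that obey the inequalities in (b), and put
\[
u(m)=\frac{m_2}{m_1},\qquad r(m)=\frac{m_2^2-m_1^2}{m_3^2-m_1^2}.
\]
By \eqref{eq:adm} there is $Y'\prec1$ so that $|r(m)-r(n_1,n_2,n_3)|\le Y'X^{-2}$ for all admissible tuples. Call $m$ \emph{crowded} if there is another such triple $m'$, not proportional to $m$, with
\[
|r(m)-r(m')|\le2Y'X^{-2},\qquad|u(m)-u(m')|\le X^{-1-\delta}.
\]
We claim that there are $\prec X^{3-\delta}$ crowded triples.

Let $p=m/m_1$, $p'=m'/m_1'$ and $p^*=(1/p_i)_i$. As $p_3^2=1+(u^2-1)/r$, we have $|p-p'|\prec X^{-1-\delta}$. So the integer vector $\nu=m\times m'$ satisfies $0<|\nu|\prec X^{1-\delta}$. Put $a=(r-1,1,-r)$, where $r=r(m)$. Then $\sum a_i=\sum a_ip_i^2=0$ and $|\sum a_ip_i'^2|\prec X^{-2}$. Hence the vector $b=(a_ip_i)_i$ is orthogonal to $p$ and $p^*$, and $|b\cdot(p'-p)|\prec X^{-2}$. The numbers $|b_i|$ and $|p\times p^*|$ are all $\succ1$ and $\prec1$. Since $\nu=m_1m_1'\,p\times(p'-p)$, we conclude that
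\begin{equation}\label{eq:nu}
\nu\cdot p=0,\qquad|\nu\cdot p^*|\prec1 .
\end{equation}
Thus $\nu$ is within $\prec1$ of the line $\R b$, and either $|\nu|\prec1$ or all $|\nu_i|\succ|\nu|$.

Now fix $\nu$. By \eqref{eq:nu},
\[
\big|\nu_1\nu_2(u+1/u)+\nu_1^2+\nu_2^2-\nu_3^2\big|=\big|(\nu_1+\nu_2u)(\nu_1+\nu_2/u)-\nu_3^2\big|\prec|\nu| .
\]
As $|u-1|\succ1$, this confines $m$ to $\prec1$ triangles in the plane $\nu^\perp$, each with a vertex at the origin and of area $\prec X^2/|\nu|$. (This is trivial when $|\nu|\prec1$.) The lattice $\nu^\perp\cap\Z^3$ has covolume $|\nu|/\gcd(\nu)$. So each triangle contains $\prec1+X^2\gcd(\nu)/|\nu|^2$ primitive vectors, and $m$ is at most $Y$ times a primitive vector. Summing over $|\nu|\prec X^{1-\delta}$ proves the claim.

By Step 1, the admissible tuples with $(m_1,m_2,m_3)$ crowded number $\prec X^{4-\delta}$.

\smallskip
\emph{Step 3: the remaining tuples.} Let $f(\mathbf n)$ be the number of remaining tuples with given $\mathbf n$, and let $\mathcal F=\sum f(\mathbf n)$. The linear relation leaves $O(X^3)$ values of $\mathbf n$, so $\mathcal F^2\ll X^3\sum f(\mathbf n)^2$. The last sum counts pairs $\mathbf m,\mathbf m'$ together with a common $\mathbf n$. Write $u,u'$ for the corresponding values of $u$.

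By definition, the number of uncrowded triples with $r$ in an interval of length $4Y'X^{-2}$ and $u$ in an interval of length $\phi$ is $\prec1+\phi X^{1+\delta}$. Moreover, $\mathbf n$ and $(m_1',m_2',m_3')$ leave $\prec1$ choices of $m_4'$, by \eqref{eq:adm}. So the pairs with $|u-u'|\le X^{-2\delta}$ contribute $\prec\mathcal FX^{1-\delta}$.

For the other pairs, choose $(m_1,m_2,m_3)$ in $O(X^3)$ ways and $(m_1',m_2',m_3')$ in $\prec X^{1+\delta}$ ways. Define $\beta,\gamma$ by $m_i'^2=\beta m_i^2+\gamma$ for $i=1,2$. Subtracting the two instances of \eqref{eq:adm} shows that $\beta\asymp1$ and
\[
|m_4'-\psi(m_4)|\prec1/X,\qquad\psi(y)=(\beta y^2+\gamma)^{1/2}.
\]
Since $u'^2-u^2=\gamma(m_1^2-m_2^2)/(m_1m_1')^2$, we have $X^{2-2\delta}\prec|\gamma|\prec X^2$. As $\psi''=\beta\gamma/\psi^3$, the range of $m_4$ splits into $O(\ell)$ intervals, on each of which $|\psi''|\asymp\mu$ for some $X^{-1-2\delta}\prec\mu\prec X^{-1}$. By van der Corput's second derivative test \cite[Theorem 2.2]{GK} and the Erd\H os--Tur\'an inequality, such an interval contains $\ll\epsilon X+X\mu^{1/3}+\mu^{-1/2}$ integers at which $\psi$ is within $\epsilon$ of an integer. Thus there are $\prec X^{2/3}$ choices of $(m_4,m_4')$, and then $\prec1$ choices of $\mathbf n$ by Step 1. Altogether
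\[
\mathcal F^2\prec\mathcal FX^{4-\delta}+X^{23/3+\delta},
\]
which gives $\mathcal F\prec X^{4-\delta}$.
\end{proof}

\section{Reduction to a finite matrix}

Fix $\alpha\in\mathcal A$ and $\lceil\ell^2\rceil$ good energies $E_i$ for which the sets $\Dc_2(E_i)$ are disjoint. Put $\Dc=\bigcup_i\Dc(E_i)$ and $N=X^{20}$. Let $E$ be one of the $E_i$, and abbreviate $\Sc=\Sc(E)$ and $\Sc_2=\Sc_2(E)$. By (a), $|\Sc|\asymp M$. We write $[h]$ for the point of $[-M,M]$ nearest to $h$.

\begin{proposition}\label{prop:reduce}
There are real symmetric matrices $A$ and $G$ indexed by $\Sc$, with $A$ depending only on the $g_q$ with $q\notin\Dc$, and $G$ only on those with $q\in\Dc(E)$, that have the following properties.
\begin{enumerate}
\item[(i)] With probability $1-O(1/X)$, for all $|t|\le\ell$, the number of eigenvalues of $H_N$ below $E+t$, minus a constant, lies between the numbers of eigenvalues of $A+G$ below $t-1/W$ and below $t+1/W$.
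\item[(ii)] With probability $1-O(1/X)$, we have $A=\diag(v_k)+F+F'$, where
\[
\|F\|\le\ell^CW,\qquad\max_{k,l}|F_{kl}|\le\ell^CW^{-1/4},\qquad\|F'\|\le\ell^CW^{1/4},
\]
$|v_k|\le2M$, and for all real $h$,
\begin{equation}\label{eq:count}
\#\{k:v_k\le h\}=\mathrm{const}+\rho[h]+O\big(W\ell^{-2}+\ell^C|[h]|^{1/2}\big).
\end{equation}
\item[(iii)] The entries of $G$ are centred Gaussians, independent up to symmetry. With $s=4W/L^2$, their variances are $s(1+O(\ell^{-9/10}))$ off the diagonal and $s(\frac12+o(1))$ on it.
\end{enumerate}
\end{proposition}

We begin with the weights $r_n$ attached to $E$ and $M$.

\begin{lemma}\label{lem:r}
We have $r_n\ll1/M$ for all $n$, and $r_n\ll1/n$ for $n\ge X$. Moreover $\sum_{n\le N^3}r_n\ll\ell$, and $\sum_{n\in I}r_n\ll\ell^{-2}$ for every interval $I$ of length $O(X\ell^{-6})$.
\end{lemma}

\begin{proof}
By (b), at most one mode of $\Sc_2$ has first coordinate $n$, and the other modes contribute $O(M_2^{-1/2})$ to $r_n$. For $n\ge X$ we have $d_{(n,m)}\gg n^2+m^2$. This proves the first two bounds.

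Let $I$ be a union of consecutive sectors, of length $\kappa X$. Counting the values of $m$ for each $n$, the number of modes with $n\in I$ and $|\Lambda_k-E|\le D$ is
\[
\ll\sum_{n\in I}\Big(1+\frac D{(D+|E-\pi^2n^2|)^{1/2}}\Big)\ll\kappa X+\sqrt D+\sqrt\kappa\,D .
\]
In particular $\rho_I(E)\ll\sqrt\kappa$. We use this bound for $X\le D\le X^2$, condition (a) for $M\le D\le X$, and the trivial bound $O(\kappa X\sqrt D)$ for $D>X^2$. Summing over dyadic $D$ gives $\sum_{n\in I}r_n\ll\ell\sqrt\kappa+\ell^CM^{-1/2}$. Take $\kappa=1$ and $\kappa\asymp\ell^{-6}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduce}]
Write $\xi_N=\xi'+\xi''$, where $\xi''$ consists of the terms with $q\in\Dc$. Put $G=PV(\xi'')P$. By (b), all $q\in\Dc_2(E)$ lie in $[X/Y,2X]$, where $w_q^2=W(1+O(\ell^{-9/10}))$. So (iii) follows from \eqref{eq:entries} and (c). For the same reason,
\[
PV(\xi'+C_N)P=(2C_N/L)P .
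\]
Below we discard events of total probability $O(1/X)$. In particular, we assume that $|g_q|\le\ell$ for $q<N$. Only the proof of (i) uses this for $q\in\Dc$.

\smallskip
\emph{Norm bounds.} We claim that
\begin{equation}\label{eq:tau}
\|T(\xi')\|\le\tau:=\ell^CW^{-3/4}.
\end{equation}
In \eqref{eq:Tnorm} we may restrict to the span of the $e_n$ with $n\le N^3$, at a cost $O(\|\xi'\|_\infty N^{-3/2})$. We are left with a matrix series $\sum g_qA_q$, where $A_q=w_qr^{1/2}e_qr^{1/2}$. Multiplication by $e_q$ connects $n$ only to $n+q$ and $|n-q|$. Therefore
\[
\sum_qA_q^2\ll W\cdot\max_nr_n\cdot\sum_{n\le N^3}r_n\ll W\ell/M .
\]
For symmetric matrices of size $n$, Tropp's inequality \cite[Theorem 4.1]{Tropp} states that
\[
\mathbb P\Big(\Big\|\sum g_qA_q\Big\|\ge t\Big)\le2n\exp\Big(-\frac{t^2}{2\|\sum A_q^2\|}\Big).
\]
This gives \eqref{eq:tau}. Also $C_N\ll W\ell$, so that $\|T(C_N)\|\ll W\ell/M$.

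By (c) and the disjointness of the sets $\Dc_2(E_i)$, a pair from $\Sc_2$ has a frequency in $\Dc$ only if both modes lie in $\Sc$. As $|\Dc|\ll\ell^2M^2$, we have $\|\xi''\|_\infty\le W^6$. So \eqref{eq:Tfar} with $D=M_2$ gives
\begin{equation}\label{eq:xi2}
\|T(\xi'')-PT(\xi'')P\|\ll W^{-4}.
\end{equation}

\smallskip
\emph{Proof of} (i). Let $T'=T(\xi'+C_N)$, and put
\[
\Sigma'=M\cdot PT'Q(\Jc_E+QT'Q)^{-1}QT'P,\qquad A=P(H_0-E+2C_N/L)P-\Sigma' .
\]
(Set $A=0$ if \eqref{eq:tau} fails.) Apply Lemma~\ref{lem:schur} to $V=V(\sigma_N)$. By \eqref{eq:tau} and \eqref{eq:xi2}, for $|t|\le\ell$,
\[
\|\Sigma(E+t)-\Sigma'\|\ll M\tau W^{-4}+M\tau^2\ell/M=o(1/W).
\]
This proves (i).

\smallskip
\emph{Proof of} (ii). Put $\Sigma_0=M\cdot PT(\xi')Q\Jc_EQT(\xi')P$ and $F'=\Sigma_0-\Sigma'$. Since $\Jc_E^{-1}=\Jc_E$,
\[
\|\Sigma_0\|\le M\tau^2\le\ell^CW,\qquad\|F'\|\ll M\tau^3+W\ell\tau\le\ell^CW^{1/4}.
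\]
The entries of $\Sigma_0$ are
\[
(\Sigma_0)_{kl}=\frac2L\sum_nb_n\int\xi'e_{n_k}e_n\int\xi'e_{n_l}e_n,\qquad b_n=\sum_{m:\,(n,m)\notin\Sc}\frac{c_m^2}{\Lambda_{(n,m)}-E},
\]
and $|b_n|\le r_n$. By \eqref{eq:entries}, each monomial $g_qg_{q'}$ occurs here for $O(1)$ values of $n$. Hence the variance of each entry is $\ll W^2\sum r_n^2\ll\ell W^{-1/2}$.

For $k\ne l$, only $O(1)$ values of $n$ contribute to the mean, which is therefore $O(W/M)$. For $k=l$ the mean is $f(n_k)+O(W/M)$, where, with $w_q$ replaced by $0$ for $q\ge N$,
\[
f(a)=\frac1L\sum_{n\ge0}b_n\big(w_{a+n}^2+w_{|a-n|}^2\big)\ll W\ell .
\]
Here we have restored the terms with frequency in $\Dc$. They involve $O(|\Dc|)$ values of $n$, none of which is the first coordinate of a mode of $\Sc_2\setminus\Sc$. So $b_n\ll M_2^{-1/2}$ for these $n$, and their total is negligible. It follows that $F=\diag(f(n_k))-\Sigma_0$ satisfies the required bounds, and that (ii) holds with
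\[
v_k=\Lambda_k-E+2C_N/L-f(n_k),
\]
provided that we verify \eqref{eq:count}.

Let $a,a'$ be in the same sector. By Lemma~\ref{lem:r}, the terms with $|n-a|\le X\ell^{-6}$ contribute $O(W\ell^{-2})$ to $f(a)-f(a')$. The $O(X)$ terms affected by the cutoff at $N$ contribute $O(WX/N)$. In all other terms, the values of $w^2$ change by $O(W\ell^{-6})$. Thus $f(a)-f(a')\ll W\ell^{-2}$. So on each sector $I$ we have
\[
v_k=\Lambda_k-E+f_I+O(W\ell^{-2})
\]
for a constant $f_I\ll W\ell$. Now apply (a) to each sector at the points $[h-f_I\pm O(W\ell^{-2})]$, and add up. The shifts $f_I$ only change the constant in \eqref{eq:count} when $|h|\le M/2$. For larger $|h|$ they are absorbed by the error $\ell^CM^{1/2}$.
\end{proof}

\section{Random matrix statistics: proof of Theorem \ref{thm:GOE}}

\subsection{The finite matrix}

We use the following case of \cite[Theorem 2.2]{LSY}.

\begin{theorem}[Landon--Sosoe--Yau]\label{thm:LSY}
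Fix $\delta,c>0$. Let $V$ be a real symmetric matrix of size $n$ with $\|V\|\le n$, and put $m_V(z)=n^{-1}\Tr(V-z)^{-1}$. Suppose that
\[
c\le\Im m_V(x+i\eta)\le1/c\qquad\text{for }|x|\le x_*,\quad\eta_*\le\eta\le10,
\]
where $n^{\delta-1}\le\eta_*\le n^{-\delta}$ and $x_*\le n^{-\delta}$. Let $n^\delta\eta_*\le t\le n^{-\delta}x_*^2$, and let $\mathcal W$ be a GOE matrix with off-diagonal variance $1/n$. Let $m_t(z)$ be the solution of $m_t=m_V(z+tm_t)$ in the upper half-plane, and put $\rho_t=\pi^{-1}\Im m_t(i0)$. Then, as $n\to\infty$, all correlation functions of the eigenvalues of $n\rho_t(V+\sqrt t\,\mathcal W)$ converge to those of $\Sine$ against smooth compactly supported test functions.
\end{theorem}

The theorem is stated in \cite{LSY} for diagonal $V$, which is equivalent by orthogonal invariance. As $\Sine$ is determined by its correlation functions, the point processes converge in distribution.

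\begin{proposition}\label{prop:RMT}
Let $A$ be a deterministic matrix satisfying the bounds in Proposition~\ref{prop:reduce}\textup{(ii)}, and let $G$ be as in \textup{(iii)}. As $X\to\infty$, the eigenvalues of $\rho(A+G)$ converge in distribution to $\Sine$, uniformly in $A$, $G$ and $\alpha$.
\end{proposition}

\begin{proof}
In distribution $G=G_0+G_1$, where $G_1$ is a GOE matrix with off-diagonal variance $s/10$ and $G_0$ is independent of it. The entries of $G_0$ are independent Gaussians with variances $s_{kl}\ll W$, and $s_{kl}=s_0(1+O(\ell^{-9/10}))$ for $k\ne l$, where $s_0=9s/10$. Put
\[
\eta_0=W\ell^{-1/4},\qquad y=W^{9/5},\qquad R(z)=(A+G_0-z)^{-1}.
\]
We claim that with probability $1-o(1)$, uniformly for $z=x+i\eta$ with $|x|\le y$ and $\eta_0\le\eta\le10M$,
\begin{equation}\label{eq:local}
\Im\Tr R(z)\asymp1,\qquad\text{and}\qquad\Im\Tr R(z)=\pi\rho+o(1)\quad\text{if }\eta\le y .
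\end{equation}

For a diagonal matrix $D$ of norm at most $1$, the function $\Tr DR$ of the underlying standard Gaussians has Lipschitz constant
\begin{equation}\label{eq:lip}
\ll(WM)^{1/2}\eta^{-2}\le\ell^{1/2}W^{-1/4}.
\end{equation}
By Gaussian concentration, applied on a net of $W^{O(1)}$ points $z$, it suffices to prove \eqref{eq:local} for $m=\E\Tr R(z)$.

By \eqref{eq:count}, for $D\ge\eta_0$ and real $x'$,
\begin{equation}\label{eq:count2}
\#\{k:|v_k-x'|\le D\}\ll D+Z,\qquad Z=\begin{cases}0,&|x'|\le2y,\\ \ell^CM^{1/2},&\text{otherwise.}\end{cases}
\end{equation}
We start from the identity
\[
1=(v_k-z)R_{kk}+(FR)_{kk}+(F'R)_{kk}+(G_0R)_{kk}.
\]
The term $(F'R)_{kk}$ is at most $\|F'\|/\eta$. Since $\E\|G_0+F+F'\|\ll y$, the $k$-th column of $(\diag(v_l)-z)R$ has expected norm $\ll1+y/\eta$. By Cauchy--Schwarz and \eqref{eq:count2},
\[
\E\sum_l|R_{lk}|\ll\Big(\sum_l\frac1{|v_l-z|^2+y^2}\Big)^{1/2}\Big(1+\frac y\eta\Big)\ll\frac{y^{1/2}}{\eta_0}\le1 .
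\]
So $\E|(FR)_{kk}|\ll\ell^CW^{-1/4}$. Gaussian integration by parts gives
\[
\E(G_0R)_{kk}=-\E\Big(R_{kk}\sum_ls_{kl}R_{ll}\Big)+O(W/\eta^2).
\]
By \eqref{eq:lip}, the inner sum has standard deviation $\ll\ell^{1/2}W^{3/4}$. Writing $\gamma_k$ for its mean, we obtain
\begin{equation}\label{eq:self}
\E R_{kk}=\frac{1+O(W^{-1/5})}{v_k-z-\gamma_k},\qquad\Im\gamma_k\ge0 .
\end{equation}

Put $u=1+\sum_k|\E R_{kk}|$ and $\omega=z+s_0m$. Then $z+\gamma_k=\omega+O(\Delta)$, where $\Delta=W\ell^{-9/10}u=o(\eta u)$. The denominator in \eqref{eq:self} thus has modulus at least $\max(\eta,|v_k-\Re\omega|-O(\Delta))$. Summing over $k$ by \eqref{eq:count2} with $x'=\Re\omega$, we get
\[
u\ll\frac{\Delta+Z}\eta+\log M,\qquad\text{hence}\qquad u\ll\frac Z\eta+\log M .
\]
In any case this gives $u\le\ell^CW^{1/4}$, so that $|\omega-z|\ll Wu=o(y)$. But then $Z=0$, so $u\ll\log M$ and $\Delta=o(\eta)$. As $\Im\omega\ge\eta$, we have $\sum_k|v_k-\omega|^{-2}\ll1/\eta$. Now \eqref{eq:self}, followed by partial summation using \eqref{eq:count}, yields
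\[
m=\sum_k\frac1{v_k-\omega}+o(1)=\rho\int_{-M}^M\frac{dh}{h-\omega}+O\Big(\frac{W\ell^{-2}+\ell^Cy^{1/2}}\eta+\frac{\ell^C}{\eta^{1/2}}\Big)+o(1).
\]
The error is $o(1)$. Taking imaginary parts proves \eqref{eq:local}.

Condition on a value of $G_0$ for which \eqref{eq:local} holds and $\|G_0\|\le M$. We apply Theorem~\ref{thm:LSY} with
\[
n=|\Sc|,\qquad V=\frac{A+G_0}M,\qquad\eta_*=\frac{\eta_0}M,\qquad x_*=\frac yM,\qquad t=\frac{ns}{10M^2}.
\]
Here $t\asymp W^{-3/2}$, $t/\eta_*\asymp\ell^{1/4}\asymp n^{1/(10B)}$ and $x_*^2/t\asymp W^{1/10}$, so the hypotheses hold with $\delta=1/(20B)$.

It remains to identify $\rho_t$. For small $\epsilon>0$ let $\zeta=i\epsilon+tm_t(i\epsilon)$. Then $\Im m_V(\zeta)/\Im\zeta\le1/t$, which by Cauchy--Schwarz gives $|m_V(\zeta)|\le t^{-1/2}$. So $|\zeta|\le\epsilon+\sqrt t\le x_*$. The function $\eta\mapsto\Im m_V(\Re\zeta+i\eta)/\eta$ is decreasing, and it exceeds $1/t$ at $\eta_*$. Hence $\Im\zeta>\eta_*$. Thus \eqref{eq:local} applies at $M\zeta$, and $n\rho_t/M=\rho+o(1)$. This proves the convergence along an arbitrary sequence of data, and so uniformly.
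\end{proof}

\subsection{Almost sure convergence}

\begin{proof}[Proof of Theorem \ref{thm:GOE}]
Take $\alpha$ uniformly distributed in $\mathcal A$, independently of the $g_q$. Fix a finite union $\mathcal B$ of bounded intervals with rational endpoints, and rationals $1\le a<b\le4$. Let $p(\mathcal B)$ be the probability that $\Sine$ has no point in $\mathcal B$. Let $\mathcal B^{\pm\epsilon}$ be obtained by enlarging or shrinking each interval by $\epsilon$, so that $p(\mathcal B^{\pm\epsilon})=p(\mathcal B)+O(\epsilon)$.

For $N=X^{20}$, let $Z(E)$ be the indicator of the event that $\rho(H_N-E)$ has no eigenvalue in $\mathcal B$. Let $\overline Z_X$ be its average over $[aX^2,bX^2]$. Choose $\lceil\ell^2\rceil$ independent uniform points $E_i$ in this interval. By Chebyshev's inequality, the mean of the $Z(E_i)$ is within $\epsilon$ of $\overline Z_X$ with probability $1-O_\epsilon(\ell^{-2})$.

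By Lemma~\ref{lem:ab} and Proposition~\ref{prop:sidon}, all the $E_i$ are good with probability $1-O(\ell^{-8})$. For good $E_i$ we have $|\Dc_2(E_i)|\prec1$. By Lemma~\ref{lem:pairs}, for every $\alpha$, a given $q$ belongs to $\Dc_2(E_{i'})$ with probability $O(X^{-1/2})$. So with probability $1-O(\ell^{-8})$ the energies are good and the sets $\Dc_2(E_i)$ are disjoint.

Proposition~\ref{prop:reduce} now provides matrices $A_i+G_i$. Let $Z_i^\pm$ be the indicator that $\rho(A_i+G_i)$ has no eigenvalue in $\mathcal B^{\pm\epsilon}$. By part (i), $Z_i^+\le Z(E_i)\le Z_i^-$ for all $i$, with probability $1-O(\ell^2/X)$. Condition on $\alpha$, on the $E_i$, and on the $g_q$ with $q\notin\Dc$. This fixes the $A_i$, which satisfy the bounds in (ii) with probability $1-O(\ell^2/X)$, and it leaves the $G_i$ independent. By Proposition~\ref{prop:RMT}, the $Z_i^\pm$ have conditional means $p(\mathcal B^{\pm\epsilon})+o(1)$. A second use of Chebyshev's inequality shows that
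\[
\overline Z_X=p(\mathcal B)+O(\epsilon)\qquad\text{with probability }1-O_\epsilon(\ell^{-2}).
\]
Since $X$ runs over powers of $2$, the series $\sum\ell^{-2}$ converges. By Borel--Cantelli, almost surely $\overline Z_X\to p(\mathcal B)$ for all choices of $\mathcal B,a,b$. By \eqref{eq:rate}, the eigenvalues of $H_N$ and $H$ of size $O(X^2)$ differ by $O(X^{-2})$. So the same limits hold with $H$ in place of $H_N$. Splitting $[0,T]$ into intervals of the form $[aX^2,bX^2]$, up to an arbitrarily small proportion, we get
\begin{equation}\label{eq:void}
\frac1T\operatorname{meas}\{E\in[0,T]:\ \rho(\lambda_j-E)\notin\mathcal B\text{ for all }j\}\longrightarrow p(\mathcal B).
\end{equation}
By Fubini's theorem, for almost every $L$ this holds almost surely.

Weyl's law for $H$ shows that the mean number of points $\rho(\lambda_j-E)$ in an interval tends to its length. For a simple limiting process, convergence of these means and of the probabilities \eqref{eq:void} implies convergence in distribution \cite[Proposition 16.17]{Kallenberg}. This is the first assertion.

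Finally, put $s_j=\rho(\lambda_{j+1}-\lambda_j)$, and take $\mathcal B=(0,s]$ and $T=\lambda_{J+1}\sim J/\rho$ in \eqref{eq:void}. We obtain
\[
\frac1J\sum_{j\le J}\max(s_j-s,0)\longrightarrow E_1(s)
\]
for rational $s>0$, and hence for all $s>0$ by monotonicity. The left side is convex in $s$ and the limit is smooth, so the right derivatives converge too. Thus $J^{-1}\#\{j\le J:s_j>s\}\to-E_1'(s)$. As $-E_1'(0)=1$, the second assertion follows.
\end{proof}

\section{Bounded Robin functions: proof of Theorems \ref{thm:gaps} and \ref{thm:PC}}

\begin{proof}[Proof of Theorem \ref{thm:gaps}]
Let $V$ be the form $\int_{\partial\Rc_L}\sigma u^2$. The statements of Section 2 apply to each of the four sides, up to signs and up to exchanging $n$ and $m$. Choose $X\ll J^{1/2}$ with $X^2\ge\lambda_J(0)$, and let $M$ be a large constant. Take an even $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $[-1,1]$, and define a finite matrix $K$ by
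\[
K_{kl}=\chi\Big(\frac{\Lambda_k-\Lambda_l}{M^2}\Big)(V-\bar d)_{kl},\qquad\Lambda_k,\Lambda_l\le4X^2 .
\]
Put $V'=V-\bar d-K$, so that the Robin Laplacian is $H_0+V'+\bar d+K$.

We first bound $K$. By \eqref{eq:entries}, the constant terms of $\sigma$ on the four sides contribute exactly $\bar d$ to $V_{kk}$, except for the $O(X)$ modes on the axes. All other contributions of a side to $V_{kl}$ are bounded by the Fourier coefficients of $\sigma$ at the frequencies of the pair $k,l$. By Lemma~\ref{lem:pairs} and Parseval's identity,
\begin{equation}\label{eq:HS}
\sum_{k,l}|K_{kl}|^2\ll_MX^{1+\epsilon}.
\end{equation}

Next, let $E\le2X^2$ and $T=d^{-1/2}V'd^{-1/2}$. The matrix $K$ is a compression of
\[
\int\widehat\chi(t)\,e^{itH_0/M^2}(V-\bar d)e^{-itH_0/M^2}\,dt,
\]
with $\widehat\chi$ integrable. So its weighted blocks obey the same bounds as those of $V-\bar d$, and \eqref{eq:Tfar} gives $\|T\|\ll M^{-1/2}$. By construction, $V'$ does not connect a mode with $|\Lambda_k-E|\le M$ to one with $|\Lambda_l-E|\le M^2/2$. Hence $PV'P=0$, and $\|PTQ\|\ll M^{-3/4}$ by \eqref{eq:Tfar}. In Lemma~\ref{lem:schur} we therefore have $\|\Sigma(E)\|\ll M^{-1/2}$. As $E$ is arbitrary, it follows that
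\[
|\lambda_j(H_0+V')-\lambda_j(0)|\ll M^{-1/2},\qquad j\le J .
\]
Choose $M$ so that this is at most $\delta/2$. The Hoffman--Wielandt inequality extends to finite rank perturbations of $H_0+V'$, by compressing to finitely many modes and passing to the limit. Together with \eqref{eq:HS} it gives
\[
\sum_j|\lambda_j(\sigma)-\bar d-\lambda_j(H_0+V')|^2\ll_MX^{1+\epsilon},
\]
and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PC}]
For $\sigma=0$ this is the theorem of Eskin, Margulis and Mozes \cite{EMM}, and we compare with that case as in \cite{RW}. The gaps $d_j(\sigma)$ are bounded, since they lie between $0$ and the gaps for the constant $\|\sigma\|_\infty$, which are bounded by \cite[Theorem 1.4]{RW}. So only pairs with $|\lambda_j(0)-\lambda_{j'}(0)|\ll1$ contribute to either sum, and by \cite{EMM} there are $O(J)$ of them.

If $d_j$ and $d_{j'}$ are both within $\delta$ of $\bar d$, then the two summands differ by $O(\delta)$. By Theorem~\ref{thm:gaps}, only $O_\delta(J^{1/2+\epsilon})$ indices are exceptional. Each of them belongs to $O(J^{1/3})$ contributing pairs, by the classical remainder bound for lattice points in an ellipse. Thus the two pair correlations differ by $O(\delta)+O_\delta(J^{-1/6+\epsilon})$. Let $J\to\infty$, and then $\delta\to0$.
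\end{proof}

\end{document}
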